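\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{observation}[theorem]{Observation}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{discussion}[theorem]{Discussion}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\cf}{{\rm cf}}
\newcommand{\otp}{{\rm otp}}
\newcommand{\Rang}{{\rm Rang}}
\newcommand{\Dom}{{\rm Dom}}
\newcommand{\MM}{{\rm MM}}
\newcommand{\WRP}{{\rm WRP}}
\newcommand{\NS}{{\rm NS}_{\omega_1}}
\newcommand{\rest}{{\restriction}}
\newcommand{\conc}{{}^\frown}
\newcommand{\chang}{\twoheadrightarrow}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
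\newcommand{\bbR}{{\mathbb R}}
\newcommand{\cF}{{\mathscr F}}
\newcommand{\cN}{{\mathscr N}}
\newcommand{\cS}{{\mathscr S}}
\newcommand{\gA}{{\mathfrak A}}

\begin{document}

\title{Martin's Maximum and Chang's conjecture for every $\mu^+$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shelah's ZFC theorems on good points and on quite free families leave out the first few uncountable cardinals. At $\aleph_1$ the obstruction is Chang's conjecture, and we deal with two questions about it:
\medskip

\noindent
(A) \quad does Martin's Maximum imply $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$?
\smallskip

\noindent
(B) \quad can $(\mu^+,\mu)\chang(\aleph_1,\aleph_0)$ hold for all infinite $\mu$ at once?
\medskip

\noindent
Both answers are positive. Under Martin's Maximum, every structure on a regular uncountable cardinal has an elementary substructure of order type $\omega_1$. The proof shows that a long generic iteration of the universe, restricted to a rank initial segment, is generic over its own last model.
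\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Content}
\bigskip

\noindent
\S0 \quad Introduction, \pageref{Intro}
\smallskip

\S(0A) \quad Background, \pageref{Background}
\smallskip

\S(0B) \quad Results, \pageref{Results}
\smallskip

\S(0C) \quad Quoting definitions and facts, \pageref{Quoting}
\bigskip

\noindent
\S1 \quad On generic iterations, \pageref{On}
\smallskip

\S(1A) \quad Systems of countable models, \pageref{Systems}
\smallskip

\S(1B) \quad The iteration is generic over its last model, \pageref{Generic}

\hskip30pt (proof of \ref{forcing})
\smallskip

\S(1C) \quad Chang submodels exist, stable families do not, \pageref{Chang}

\hskip30pt (proofs of \ref{main}, \ref{concl})
\bigskip

\section{Introduction}\label{Intro}

\subsection{Background}\label{Background}\
\medskip

Let $\mu>\cf(\mu)=\aleph_0$. A family of more than $\mu$ functions from $\omega$ to $\mu$ is never free, but its small subfamilies may be. Shelah \cite{Sh1008} studies how much freeness ZFC provides, and the related bad set for the ideal $\check I[\mu^+]$. Following Kojman--Milovich--Spadaro \cite{KMS} (see also \cite{SV}), he obtains scales which are good in the cofinalities $\aleph_n$ for $n\ge4$. For uncountable $\cf(\mu)$ he also obtains systems which are free up to pieces of size $<\theta^{+4}$, in a range of cardinals above $\theta$.

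The lowest level is not reached by these methods. There one asks for $\mu^+$ countable subsets of $\mu$ such that no countable set includes uncountably many of them. Such a family exists if $\square_\mu$ holds. It does not exist if Chang's conjecture $(\mu^+,\mu)\chang(\aleph_1,\aleph_0)$ holds, and then the bad set is stationary.

Levinski--Magidor--Shelah \cite{LMS} proved this conjecture consistent for $\mu=\aleph_\omega$. Eskew--Hayut \cite{EH1} obtained many single instances from a supercompact cardinal, and all instances with $\mu$ regular together from a huge cardinal. In \cite{EH2} they treat bounded intervals of singular cardinals, for example all those below $\aleph_{\omega^\omega}$. They also show that the fully global conjecture, with arbitrary targets, is inconsistent. In these models for singular $\mu$, a smaller singular cardinal is collapsed so that its successor becomes $\aleph_1$. We know of no earlier model in which $(\mu^+,\mu)\chang(\aleph_1,\aleph_0)$ holds for every $\mu$.

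Martin's Maximum ($\MM$) was known to decide the neighbouring statements. It implies $(\aleph_2,\aleph_1)\chang(\aleph_1,\aleph_0)$, by Foreman--Magidor--Shelah \cite{FMS}. For $\mu>\cf(\mu)=\aleph_0$ it implies that the bad set is stationary in cofinality $\aleph_1$, by Magidor (see \cite{CM}). For such $\mu$ and $1\le n<\omega$ it refutes $(\mu^+,\mu)\chang(\aleph_{n+1},\aleph_n)$, by Sharon--Viale \cite{SV}. As far as we know the case $n=0$ was undecided, even for $\mu=\aleph_\omega$.

Our proof has several ancestors. The critical sequence of an iterated ultrapower is Prikry generic over the last model; see Bukovsk\'y \cite{Bu} and Dehornoy \cite{De}. We prove an analogue for generic ultrapowers. The forcing resembles Magidor's \cite{Ma}, with $\in$-chains of countable models in place of ordinals, as in Todor\v{c}evi\'c's side conditions. The models may grow without acquiring countable ordinals, as in \cite{FMS}. Claverie--Schindler \cite{CS} and Asper\'o--Schindler \cite{AS} use a different method, going back to Jensen, to make an initial segment of the universe a generic iterate while preserving stationary sets. There the first model of the iteration is countable. Here it must be uncountable, with a prescribed cardinal of it equal to $\omega_1$.

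\subsection{Results}\label{Results}\
\medskip

The definitions are collected in \S(0C), and the proofs are in \S1. All structures have countable vocabulary.

\begin{theorem}\label{main}
Assume $\MM$.

\noindent
1) If $\lambda$ is regular uncountable, then every structure with universe $\lambda$ has an elementary substructure whose universe $B$ has order type $\omega_1$.

\noindent
2) $(\mu^+,\mu)\chang(\aleph_1,\aleph_0)$ holds for every infinite cardinal $\mu$. In particular,
\[
(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0).
\]

\noindent
3) Assume also $\MM^{++}$ and $\lambda\ge\aleph_3$, and let $S_\alpha\subseteq\lambda$ be stationary for $\alpha<\lambda$. Then in part (1) we can add that $\{\otp(B\cap\gamma):\gamma\in B\cap S_\alpha\}$ is stationary in $\omega_1$ for every $\alpha\in B$.
\end{theorem}

By \cite{FMS}, one supercompact cardinal therefore suffices for the consistency of part (2). The theorem rests on a new forcing, whose properties need only stationary reflection and precipitousness.

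\begin{theorem}\label{forcing}
Assume that $\WRP$ holds, $\NS$ is precipitous, $\lambda=\cf(\lambda)>2^{\aleph_1}$ and $x\in V_{\lambda+\omega}$. Then some forcing which preserves stationary subsets of $\omega_1$ adds a set $X$ such that:
\begin{enumerate}
\item[$(a)$] $x\in X\prec((V_{\lambda+\omega})^V,\in)$;
\item[$(b)$] $\otp(X\cap\lambda)=\omega_1$;
\item[$(c)$] if $S\in X$ is a stationary subset of $\lambda$ in $V$, then $\{\otp(X\cap\gamma):\gamma\in X\cap S\}$ is stationary in $\omega_1$.
\end{enumerate}
\end{theorem}

In the terms of \cite{Sh1008} and \cite{KMS} we get the following.

\begin{conclusion}\label{concl}
Assume $\MM$. Let $\mu$ be an uncountable cardinal and $J$ a proper ideal on $\omega$.

\noindent
1) Let $\lambda>\mu$ be regular, and let $a_\alpha\subseteq\mu$ be countable for $\alpha<\lambda$. Then stationarily many $\delta<\lambda$ of cofinality $\aleph_1$ have an unbounded subset $B$ with $\bigcup_{\alpha\in B}a_\alpha$ countable.

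\noindent
2) No $\cF\subseteq{}^\omega\mu$ of cardinality $>\mu$ is $(\aleph_1,J)$-stable or $(\aleph_2,\aleph_1,J)$-free.

\noindent
3) If $\cf(\mu)=\aleph_0$ and $n<\omega$, then $(\mu^+,\mu)\chang(\aleph_{n+1},\aleph_n)$ holds if and only if $n=0$.

\noindent
4) The space $2^{\aleph_\omega}$ with the $G_\delta$ topology has Noetherian type at least $\aleph_2$.
\end{conclusion}

\begin{discussion}\label{idea}
1) Here is the idea. Iterate generic ultrapowers by $\NS$ for $\lambda$ steps, obtaining $j:V\to M$. Then $\omega_1^M=\lambda$. So the image $j[\lambda]$ has order type $\omega_1^M$, and it is an elementary substructure of $j(\gA)$ for every structure $\gA\in V$ on $\lambda$. Moreover, the stationary sets of $M$ are stationary in the universe where the iteration lives. What has to be shown is that $j[\lambda]$ lies in a \emph{forcing} extension of $M$. Then $M$ satisfies \ref{forcing}, and so does $V$ by elementarity.

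\noindent
2) PFA does not suffice for \ref{main}. Magidor showed that it is consistent with $\square_{\aleph_\omega,\aleph_2}$ (see \cite{CM}), which refutes Chang's conjecture at $\aleph_\omega$.

\noindent
3) We do not settle the question in \cite{Sh1008} of whether the bad set can reflect in cofinality $\aleph_n$. Also, $\MM$ implies $2^{\aleph_0}=\aleph_2$, and we do not know whether the statement in \ref{main}(2) is consistent with GCH.
\end{discussion}

\subsection{Quoting definitions and facts}\label{Quoting}\
\medskip

\begin{notation}
Stronger forcing conditions are smaller. Finite sets count as countable. We write $j[A]$ for the pointwise image of $A$, and $\NS$ for the non-stationary ideal on $\omega_1$.
\end{notation}

\begin{definition}\label{axioms}
1) $(\lambda,\mu)\chang(\lambda',\mu')$ means that every structure with universe $\lambda$ has an elementary substructure whose universe $B$ satisfies $|B|=\lambda'$ and $|B\cap\mu|=\mu'$.

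\noindent
2) $\MM$ says that if $\bbP$ preserves stationary subsets of $\omega_1$, then any $\aleph_1$ dense subsets of $\bbP$ are met by a filter. $\MM^{++}$ adds that the filter can be chosen to interpret $\aleph_1$ given names for stationary subsets of $\omega_1$ as stationary sets.

\noindent
3) $\WRP$ says that for every set $H\supseteq\omega_1$ and every stationary $\cS\subseteq[H]^{\aleph_0}$ there is $Y$ such that $\omega_1\subseteq Y\subseteq H$, $|Y|=\aleph_1$ and $\cS\cap[Y]^{\aleph_0}$ is stationary in $[Y]^{\aleph_0}$.
\end{definition}

\begin{definition}[\cite{Sh1008}, \cite{KMS}]\label{free}
Let $\cF\subseteq{}^\omega\mu$ and let $J$ be an ideal on $\omega$.

\noindent
1) $\cF$ is $(\aleph_1,J)$-stable if for each countable $a$, only countably many $f\in\cF$ satisfy $f^{-1}[a]\notin J$.

\noindent
2) $\cF$ is $(\aleph_2,\aleph_1,J)$-free if each subfamily of size $\le\aleph_1$ can be divided into countable pieces, and sets $s_f\in J$ can be chosen, so that $f(n)\ne g(n)$ whenever $f,g$ are in different pieces and $n\notin s_f\cup s_g$.

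\noindent
3) The Noetherian type of a space is the least infinite $\theta$ for which it has a base in which each member is included in fewer than $\theta$ members.
\end{definition}

\begin{fact}\label{mmfacts}
Assume $\MM$.

\noindent
1) (\cite{FMS}; see also \cite[Ch.~37]{Je}.) $2^{\aleph_1}=\aleph_2$, $\WRP$ holds, $\NS$ is $\aleph_2$-saturated and hence precipitous, and $(\aleph_2,\aleph_1)\chang(\aleph_1,\aleph_0)$.

\noindent
2) (\cite{SV}.) If $\mu>\cf(\mu)=\aleph_0$ and $1\le n<\omega$, then $(\mu^+,\mu)\chang(\aleph_{n+1},\aleph_n)$ fails.
\end{fact}

\begin{definition}\label{genit}
A \emph{generic iteration} of $V$, in a forcing extension, consists of models $M_\xi$, filters $G_\xi$ and commuting elementary embeddings $j_{\xi,\eta}:M_\xi\to M_\eta$ such that:
\begin{enumerate}
\item[$(a)$] $M_0=V$, and direct limits are taken at limit stages;
\item[$(b)$] $G_\xi$ is $M_\xi$-generic for $\bbQ_\xi$, the poset of stationary subsets of $\kappa_\xi:=\omega_1^{M_\xi}$ in the sense of $M_\xi$, ordered by inclusion;
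\item[$(c)$] $j_{\xi,\xi+1}:M_\xi\to M_{\xi+1}$ is the ultrapower by $G_\xi$.
\end{enumerate}
\end{definition}

\begin{fact}\label{itfacts}
Assume that $\NS$ is precipitous.

\noindent
1) The models of any generic iteration of $V$ are well founded, so we take them to be transitive. See \cite[Lemma 3.10]{Wo} or \cite[\S1]{La}. There this is stated for transitive set models containing the length of the iteration; the version for $V$ follows by reflection.

\noindent
2) The sequence of the $\kappa_\xi$ is increasing and continuous. For $\xi<\eta$ the critical point of $j_{\xi,\eta}$ is $\kappa_\xi$. Hence $\Rang(j_{\xi,\eta})\cap\kappa_\eta=\kappa_\xi$, and $j_{\xi,\eta}(b)=j_{\xi,\eta}[b]$ when $b$ is countable in $M_\xi$.

\noindent
3) For $T\in\bbQ_\xi$ we have $T\in G_\xi$ if and only if $\kappa_\xi\in j_{\xi,\xi+1}(T)$. Each member of $M_{\xi+1}$ has the form $j_{\xi,\xi+1}(F)(\kappa_\xi)$ with $F\in M_\xi$. Hence each member of $M_\eta$ has the form $j_{0,\eta}(F)(\kappa_{\xi_1},\dots,\kappa_{\xi_n})$, where $F\in V$ has domain $(\omega_1^V)^n$ and $\xi_1,\dots,\xi_n<\eta$.

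\noindent
4) Suppose that, in $M_\xi$, the sequence $\bar Y=\langle Y_i:i<\omega_1\rangle$ is an increasing continuous chain of countable sets with union $Y$. Then, by continuity,
\[
j_{\xi,\xi+1}(\bar Y)(\kappa_\xi)=j_{\xi,\xi+1}[Y].
\]
In particular this set belongs to $M_{\xi+1}$ and is countable there.
\end{fact}

\section{On generic iterations}\label{On}

\subsection{Systems of countable models}\label{Systems}\
\medskip

In this subsection we work in ZFC, with a fixed regular $\lambda>\aleph_1$.

\begin{notation}
For $\alpha<\lambda$ let $H_\alpha=V_{\lambda+\omega\cdot\alpha+\omega}$. Let $\cN_\alpha$ be the set of countable elementary submodels of $(H_\alpha,\in)$.
\end{notation}

The height of $H_\alpha$ has cofinality $\omega$. Consequently a model can be made closed under a function by putting countably many elements into it, and it stays closed when it grows. This phenomenon is well known; compare \cite{MPS}.

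\begin{observation}\label{cone}
1) Let $d$ be a function from a subset of $H_\alpha$ to the countable subsets of $H_\alpha$. There is a countable $c\subseteq H_\alpha$ which \emph{captures} $d$, meaning that if $c\subseteq N\in\cN_\alpha$ and $y\in N\cap\Dom(d)$, then $d(y)\subseteq N$.

\noindent
2) Every $\subseteq$-cofinal subset of $\cN_\alpha$ is stationary in $[H_\alpha]^{\aleph_0}$.
\end{observation}

\begin{proof}
1) For $n<\omega$ let $R_n=\{(y,z):z\in d(y)\}\cap V_{\lambda+\omega\cdot\alpha+n}$, and let $c=\{R_n:n<\omega\}$. If $c\cup\{y\}\subseteq N$, then each set $\{z:(y,z)\in R_n\}$ is a countable member of $N$, hence a subset of $N$. The union of these sets is $d(y)$.

\noindent
2) Each club contains all countably infinite sets closed under a suitable function $d$ defined on the finite subsets of $H_\alpha$. Now use part (1).
\end{proof}

\begin{definition}\label{poset}
Let $\beta\le\lambda$.

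\noindent
1) $\bbP_\beta$ is the set of pairs $p=(u^p,\langle N^p_\alpha:\alpha<\beta\rangle)$ such that:
\begin{enumerate}
\item[$(a)$] $u^p$ is a finite subset of $\beta$;
\item[$(b)$] each $N^p_\alpha$ is a countable subset of $H_\alpha$;
\item[$(c)$] if $\alpha\in u^p$, then $N^p_\alpha\in\cN_\alpha$ and $p\rest\alpha\in N^p_\alpha$, where
\[
p\rest\alpha:=(u^p\cap\alpha,\langle N^p_\gamma:\gamma<\alpha\rangle);
\]
\item[$(d)$] if $\beta>0$, then $0\in u^p\subseteq N^p_0$.
\end{enumerate}

\noindent
2) $q\le p$ means that $u^q\supseteq u^p$, that $N^q_\alpha\supseteq N^p_\alpha$ for all $\alpha<\beta$, and that $N^q_\alpha\cap\omega_1=N^p_\alpha\cap\omega_1$ for all $\alpha\in u^p$.

\noindent
3) For $\beta<\lambda$, $r\in\bbP_\beta$ and $N\in\cN_\beta$, the pair $r\conc N$ is obtained from $r$ by adding $\beta$ to $u^r$ and putting $N$ in place $\beta$.
\end{definition}

\begin{remark}\label{basic}
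1) $\bbP_0$ has a single member, and $\bbP_\beta\subseteq H_\alpha$ when $\beta\le\alpha<\lambda$.

\noindent
2) $r\conc N\in\bbP_{\beta+1}$ exactly when $r\in N$ and either $\beta=0$ or $\beta\in N^r_0$. In that case every extension of $r\conc N$ has the form $r'\conc N'$ with $r'\le r$, $N'\supseteq N$ and $N'\cap\omega_1=N\cap\omega_1$.

\noindent
3) For $\alpha\notin u^p$ the set $N^p_\alpha$ restricts the model which may later be put in place $\alpha$. By \ref{cone} it does the work of a club, or of a measure one set in \cite{Ma}. Clause $(d)$ is what ties the size of the bottom model to the length of the chain: a place can be used only if it belongs to the bottom model.
\end{remark}

We analyse how a dense set can be entered by adding finitely many models.

\begin{definition}\label{leads}
Let $1\le\beta\le\gamma\le\lambda$, let $D\subseteq\bbP_\gamma$ be open, let $r\in\bbP_\beta$, and let $v\subseteq[\beta,\gamma)$ be finite. We say that $(r,v)$ \emph{leads into} $D$ if, for all countable sets $c_\alpha\subseteq H_\alpha$ $(\alpha\in v)$, there is $q\in D$ with
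\[
q\rest\beta=r,\qquad u^q\setminus\beta=v,\qquad c_\alpha\subseteq N^q_\alpha\ \text{ for }\alpha\in v.
\]
This implies $v\subseteq N^r_0$. A sequence $\langle c_\alpha:\alpha\in v\rangle$ for which there is no such $q$ is called a \emph{counterexample} for $(r,v)$.
\end{definition}

\begin{claim}\label{tree}
Let $1\le\beta\le\gamma\le\lambda$ and let $D\subseteq\bbP_\gamma$ be dense and open.

\noindent
1) The set of $r\in\bbP_\beta$ such that $(r,v)$ leads into $D$ for some $v$ is dense and open.

\noindent
2) Suppose that $r\in\bbP_\beta$, $(r,v)$ leads into $D$, $v\ne\emptyset$ and $\alpha=\min(v)$. Then there is $s\in\bbP_\alpha$ such that $s\rest\beta=r$, $u^s=u^r$, and
\[
\{N\in\cN_\alpha:\ s\conc N\in\bbP_{\alpha+1}\text{ and }(s\conc N,v\setminus\{\alpha\})\text{ leads into }D\}
\]
is stationary.
\end{claim}

\begin{proof}
1) For openness, let $(r,v)$ lead into $D$, let $r'\le r$, and let $\langle c_\alpha:\alpha\in v\rangle$ be given. Apply \ref{leads} to $(r,v)$ and the sets $c_\alpha\cup\{r'\}$, obtaining $q$. Let $q'$ be the result of replacing $q\rest\beta$ by $r'$. For $\alpha\in v$, the pair $q'\rest\alpha$ is definable from $q\rest\alpha$ and $r'$, so it belongs to $N^q_\alpha$. Hence $q'$ is a condition. It extends $q$, so $q'\in D$. Thus $(r',v)$ leads into $D$.

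For density, suppose that no $r'\le r$ is in the set. For each $r'\le r$ and each finite $v\subseteq N^{r'}_0\cap[\beta,\gamma)$, choose a counterexample $\langle c^{r',v}_\alpha:\alpha\in v\rangle$. For $\alpha\in[\beta,\gamma)$ let $d_\alpha(r')$ be the union of the sets $c^{r',v}_\alpha$ over all such $v$ containing $\alpha$. It is countable because $N^{r'}_0$ is. Let $c_\alpha\subseteq H_\alpha$ be a countable set which captures $d_\alpha$ and contains $\beta$.

Define $p\in\bbP_\gamma$ by $p\rest\beta=r$, $u^p=u^r$, and $N^p_\alpha=c_\alpha$ for $\alpha\in[\beta,\gamma)$. Choose $q\le p$ in $D$, and let $r'=q\rest\beta$ and $v=u^q\setminus\beta$. Then $r'\le r$ and $v\subseteq N^{r'}_0$. For $\alpha\in v$, the model $N^q_\alpha$ contains $q\rest\alpha$ and $\beta$, hence it contains $r'$. As it includes $c_\alpha$, it includes $d_\alpha(r')\supseteq c^{r',v}_\alpha$. This contradicts the choice of the counterexample for $(r',v)$.
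\smallskip

\noindent
2) Let $v'=v\setminus\{\alpha\}$. For each $t\in\bbP_{\alpha+1}$ such that $(t,v')$ does not lead into $D$, choose a counterexample $\langle c^t_\varepsilon:\varepsilon\in v'\rangle$. For $\varepsilon\in v'$ let $c_\varepsilon\subseteq H_\varepsilon$ be a countable set which captures $t\mapsto c^t_\varepsilon$ and contains $\alpha$.

Let $c_\alpha\subseteq H_\alpha$ be any countable set. Apply \ref{leads} to $(r,v)$ and $\langle c_\varepsilon:\varepsilon\in v\rangle$, obtaining $q$, and let $t=q\rest(\alpha+1)$. Then $t\in N^q_\varepsilon$ for $\varepsilon\in v'$. If $(t,v')$ did not lead into $D$, we would have $c^t_\varepsilon\subseteq N^q_\varepsilon$ for all $\varepsilon\in v'$, contrary to the choice of these sets. So $(t,v')$ leads into $D$. Also $t=s\conc N$, where $s\in N$, $c_\alpha\subseteq N$, $s\rest\beta=r$ and $u^s=u^r$.

Thus the models $N$ which contain a suitable $s$ are cofinal in $\cN_\alpha$. They form a stationary set by \ref{cone}(2). By Fodor's lemma a single $s$ serves stationarily many of them.
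\end{proof}

\subsection{The iteration is generic over its last model}\label{Generic}\
\medskip

In this subsection we assume that $\WRP$ holds, $\NS$ is precipitous and $\lambda=\cf(\lambda)>2^{\aleph_1}$.

\begin{definition}\label{iteration}
Let $\langle\bbR_\eta:\eta\le\lambda\rangle$ be the finite support iteration which adds a generic iteration of $V$. That is, the generic $\bar G\rest\eta=\langle G_\xi:\xi<\eta\rangle$ for $\bbR_\eta$ determines $M_\eta$ as in \ref{genit}, and at stage $\eta$ we force over $V[\bar G\rest\eta]$ with $\bbQ_\eta$. We write $\bar G$ for $\bar G\rest\lambda$.
\end{definition}

\begin{claim}\label{correct}
1) $\bbR_\lambda$ satisfies the $\lambda$-c.c.

\noindent
2) $\kappa_\lambda=\lambda=\omega_1^{V[\bar G]}$.

\noindent
3) If $S\in M_\lambda$ is a stationary subset of $\lambda$ in $M_\lambda$, then $S$ is stationary in $V[\bar G]$.
\end{claim}

\begin{proof}
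1) By \ref{itfacts}(3), each member of $\bbQ_\xi$ is named by a function $F:\omega_1^n\to\mathcal P(\omega_1)$ from $V$ together with $n$ ordinals below $\xi$. By induction on $\eta$, the conditions using only such names are dense in $\bbR_\eta$. For $\eta<\lambda$ there are at most $2^{\aleph_1}+|\eta|<\lambda$ of them. Since the supports are finite, the $\Delta$-system lemma gives the $\lambda$-c.c.\ for $\bbR_\lambda$.
\smallskip

\noindent
2) By part (1), $\lambda$ stays regular. Counting names in the same way gives $\kappa_\eta<\lambda$ for $\eta<\lambda$. Hence $\kappa_\lambda=\lambda$ by \ref{itfacts}(2). So every ordinal below $\lambda$ is countable in $M_\lambda\subseteq V[\bar G]$.
\smallskip

\noindent
3) Let $w\in\bbR_\lambda$ force that $S=j_{0,\lambda}(F)(\kappa_{\xi_1},\dots,\kappa_{\xi_n})$ is stationary in $M_\lambda$ and that $\dot C$ is a club of $\lambda$. Then $w$ forces $\{\zeta:\kappa_\zeta\in\dot C\}$ to be a club. By the chain condition there is a club $E\in V$ of $\lambda$ such that $w\Vdash\kappa_\zeta\in\dot C$ for all $\zeta\in E$. Choose $\zeta\in E$ above $\xi_1,\dots,\xi_n$ and above the support of $w$. By elementarity, $w$ forces $j_{0,\zeta}(F)(\kappa_{\xi_1},\dots,\kappa_{\xi_n})\in\bbQ_\zeta$. Extend $w$ by putting this set in coordinate $\zeta$. The new condition forces $\kappa_\zeta\in S\cap\dot C$.
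\end{proof}

\begin{convention}\label{conv}
Inside $M_\eta$ the notions of \S(1A) are computed with $j_{0,\eta}(\lambda)$ in place of $\lambda$. We let $\bbP^\eta=j_{0,\eta}(\bbP_\eta)$, which is the poset $\bbP_{j_{0,\eta}(\eta)}$ of $M_\eta$.
\end{convention}

The model in place $j_{0,\eta}(\xi)$ is meant to approximate the range of $j_{\xi,\eta}$. We now single out the conditions which describe the iteration correctly.

\begin{definition}\label{true}
For $\eta\le\lambda$ let $\Gamma_\eta\in V[\bar G\rest\eta]$ be the set of $p\in\bbP^\eta$ such that for every $\xi<\eta$, with $\alpha=j_{0,\eta}(\xi)$:
\begin{enumerate}
\item[$(i)$] $p\rest\alpha\in\Rang(j_{\xi,\eta})$;
\item[$(ii)$] $N^p_\alpha\subseteq\Rang(j_{\xi,\eta})$;
\item[$(iii)$] if $\alpha\in u^p$, then $N^p_\alpha\cap\kappa_\eta=\kappa_\xi$.
\end{enumerate}
\end{definition}

By \ref{poset}(1)$(d)$ and clause $(ii)$ for $\xi=0$, every $p\in\Gamma_\eta$ satisfies $u^p\subseteq j_{0,\eta}[\eta]$. Note also that $\Rang(j_{\xi,\eta})$ increases with $\xi$.

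\begin{claim}\label{directed}
Let $1\le\eta\le\lambda$, $p,q\in\Gamma_\eta$ and $y\in(H_0)^V$. Then there is $r\in\Gamma_\eta$ with $r\le p,q$ and $j_{0,\eta}(y)\in N^r_0$.
\end{claim}

\begin{proof}
Let $u^r=u^p\cup u^q$, and for $\alpha\notin u^r$ let $N^r_\alpha=N^p_\alpha\cup N^q_\alpha$. We define $N^r_\alpha$ for the finitely many $\alpha=j_{0,\eta}(\xi)\in u^r$ in increasing order, so that
\begin{enumerate}
\item[$(*)_1$] $N^r_\alpha\in\Rang(j_{\xi+1,\eta})$.
\end{enumerate}
Once this has been done below $j_{0,\eta}(\zeta)$, where $\zeta<\eta$, we have
\begin{enumerate}
\item[$(*)_2$] $r\rest j_{0,\eta}(\zeta)\in\Rang(j_{\zeta,\eta})$.
\end{enumerate}
Indeed, this restriction is definable in $M_\eta$ from the corresponding restrictions of $p$ and $q$ and finitely many sets covered by $(*)_1$. All of these lie in $\Rang(j_{\zeta,\eta})$.

Suppose we have reached $\alpha=j_{0,\eta}(\xi)\in u^r$. Let $k=j_{\xi,\xi+1}$ and $\beta=j_{0,\xi}(\xi)$. Let
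\[
b=N^p_\alpha\cup N^q_\alpha\cup\{r\rest\alpha,\ j_{0,\eta}(y)\}.
\]
In $M_\eta$ this is a countable subset of $H_\alpha$. It is included in $\Rang(j_{\xi,\eta})$, by $(ii)$ and $(*)_2$. It is a member of $\Rang(j_{\xi+1,\eta})$: this is trivial if $\xi+1=\eta$, and otherwise follows from $(i)$ for $\xi+1$. So $b=j_{\xi+1,\eta}(b')$ for a set $b'\subseteq\Rang(k)$ which is countable in $M_{\xi+1}$.

Write $b'=k(F)(\kappa_\xi)$, where in $M_\xi$ each value of $F$ is a countable subset of $H_\beta$. In $M_\xi$ choose $Y\prec H_\beta$ of size $\aleph_1$ which includes $\omega_1$ and all values of $F$. Then $b'\subseteq k(Y)\cap\Rang(k)=k[Y]$. By \ref{itfacts}(4), $k[Y]$ is a countable elementary submodel of $k(H_\beta)$ in $M_{\xi+1}$. Put
\[
N^r_\alpha=j_{\xi+1,\eta}(k[Y])=j_{\xi,\eta}[Y].
\]
This model includes $b$ and satisfies $(*)_1$, $(ii)$ and $(iii)$.

The resulting $r$ is a condition. It satisfies $(i)$ by $(*)_2$, so $r\in\Gamma_\eta$. It extends $p$ and $q$, because $(iii)$ determines the intersections with $\kappa_\eta$.
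\end{proof}

The next claim describes how correct conditions pass to later models. Its second part is the only place where $\WRP$ is used.

\begin{claim}\label{step}
Let $\xi<\lambda$, $\beta=j_{0,\xi}(\xi)$ and $r\in\Gamma_\xi$.

\noindent
1) Suppose that $\xi\le\eta\le\lambda$, $p\in j_{0,\xi}(\bbP_\eta)$, $p\rest\beta=r$ and $u^p=u^r$. Then $j_{\xi,\eta}(p)\in\Gamma_\eta$.

\noindent
2) Suppose that, in $M_\xi$, the set $\cS\subseteq\cN_\beta$ is stationary and $r\conc N\in\bbP_{\beta+1}$ for all $N\in\cS$. Then some $T\in\bbQ_\xi$ with $T\subseteq\{N\cap\kappa_\xi:N\in\cS\}$ forces the following over $V[\bar G\rest\xi]$, where $k=j_{\xi,\xi+1}$:
\[
\text{there is }N^*\in k(\cS)\text{ with }N^*\cap\kappa_{\xi+1}=\kappa_\xi\text{ and }k(r)\conc N^*\in\Gamma_{\xi+1}.
\]
\end{claim}

\begin{proof}
1) Let $\zeta<\eta$ and $\alpha=j_{0,\xi}(\zeta)$. The restriction of $j_{\xi,\eta}(p)$ to $j_{0,\eta}(\zeta)$ is $j_{\xi,\eta}(p\rest\alpha)$. Its entry in place $j_{0,\eta}(\zeta)$ is $j_{\xi,\eta}(N^p_\alpha)=j_{\xi,\eta}[N^p_\alpha]$. If $\zeta<\xi$, clauses $(i)$--$(iii)$ for $\zeta$ follow by applying $j_{\xi,\eta}$ to the same clauses for $r$. If $\zeta\ge\xi$, then $(i)$ and $(ii)$ hold because $\Rang(j_{\xi,\eta})\subseteq\Rang(j_{\zeta,\eta})$, and $(iii)$ is vacuous.
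\smallskip

\noindent
2) Work in $M_\xi$. By $\WRP$ choose $Y$ with $\omega_1\subseteq Y\subseteq H_\beta$ and $|Y|=\aleph_1$ to which $\cS$ reflects. Let $\langle Y_i:i<\omega_1\rangle$ be an increasing continuous chain of countable sets with union $Y$. Then
\[
T=\{i<\omega_1:Y_i\in\cS\text{ and }Y_i\cap\omega_1=i\}
\]
is stationary. Suppose that $T\in G_\xi$, so $\kappa_\xi\in k(T)$. By \ref{itfacts}(4), the set $N^*=k[Y]$ belongs to $k(\cS)$ and satisfies $N^*\cap\kappa_{\xi+1}=\kappa_\xi$. In particular $k(r)\conc N^*\in\bbP^{\xi+1}$. Clauses $(i)$--$(iii)$ hold for $\zeta<\xi$ as in part (1). They hold for $\xi$ since $k(r)\in\Rang(k)$ and $N^*\subseteq\Rang(k)$.
\end{proof}

\begin{claim}\label{generic}
For every $\eta\le\lambda$, $\bbR_\eta$ forces that $\Gamma_\eta$ meets every dense open subset of $\bbP^\eta$ which belongs to $M_\eta$.
\end{claim}

\begin{proof}
We use induction on $\eta$. The case $\eta=0$ is trivial.
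\medskip

\noindent
\underline{Case 1}: $\eta=\xi+1$.

Work in $V[\bar G\rest\xi]$, and let $\beta=j_{0,\xi}(\xi)$. Write $k$ for $j_{\xi,\xi+1}$. Any dense open subset of $\bbP^\eta$ in $M_\eta$ will have the form $k(\bar D)(\kappa_\xi)$, where in $M_\xi$ the sequence $\bar D=\langle D_i:i<\omega_1\rangle$ consists of dense open subsets of $\bbP_{\beta+1}$. Fix such a $\bar D$ and a condition $T_0\in\bbQ_\xi$. It suffices to find $T\subseteq T_0$ forcing that $\Gamma_\eta$ meets $k(\bar D)(\kappa_\xi)$.

If $\xi=0$, let $r_0$ be the only member of $\bbP^0$. Otherwise $\Gamma_\xi\ne\emptyset$ by the induction hypothesis, and \ref{directed} with $y=\xi$ gives $r_0\in\Gamma_\xi$ such that $\beta\in N^{r_0}_0$. In $M_\xi$ define, for $r\le r_0$,
\[
\cS_r=\{N\in\cN_\beta:\ N\cap\omega_1\in T_0\text{ and }r\conc N\in D_{N\cap\omega_1}\}.
\]
\begin{enumerate}
\item[$\boxplus_1$] In $M_\xi$, the set of $r\le r_0$ with $\cS_r$ stationary is open, and dense below $r_0$.
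\end{enumerate}

It is open because if $r'\le r$, then every $N\in\cS_r$ containing $r'$ belongs to $\cS_{r'}$. For density, let $r\le r_0$, and let $c\subseteq H_\beta$ be countable. As $T_0$ is stationary, there is $N\in\cN_\beta$ with $c\cup\{r\}\subseteq N$ and $i:=N\cap\omega_1\in T_0$. By \ref{basic}(2), $r\conc N$ is a condition. Extend it to some $r'\conc N'\in D_i$. Then $N'\cap\omega_1=i$, so $N'\in\cS_{r'}$. Also $c\subseteq N'$, $r'\le r$ and $r'\in N'$. By \ref{cone}(2) and Fodor's lemma, $\cS_{r'}$ is stationary for some $r'\le r$. This proves $\boxplus_1$.

By the induction hypothesis and the directedness of $\Gamma_\xi$, there is $r\in\Gamma_\xi$ below $r_0$ with $\cS_r$ stationary in $M_\xi$. Apply \ref{step}(2) to $r$ and $\cS_r$. The resulting $T$ is included in $T_0$. Since $N^*\in k(\cS_r)$ and $N^*\cap\kappa_{\xi+1}=\kappa_\xi$, the condition $T$ forces
\[
k(r)\conc N^*\in\Gamma_\eta\cap k(\bar D)(\kappa_\xi).
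\]

\noindent
\underline{Case 2}: $\eta$ is a limit ordinal.

We first prove the following statement by induction on $|v|$, simultaneously for all $\xi$ and all generics $\bar G\rest\xi$.
\begin{enumerate}
\item[$\boxplus_2$] Let $1\le\xi<\eta$ and $r\in\Gamma_\xi$. Suppose that, in $M_\xi$, the set $D$ is dense and open in $j_{0,\xi}(\bbP_\eta)$ and $(r,v)$ leads into $D$. Then some condition in the quotient $\bbR_\eta/(\bar G\rest\xi)$ forces that $\Gamma_\eta$ meets $j_{\xi,\eta}(D)$.
\end{enumerate}

If $v=\emptyset$, there is $q\in D$ with $q\rest j_{0,\xi}(\xi)=r$ and $u^q=u^r$. Then $j_{\xi,\eta}(q)\in\Gamma_\eta$ by \ref{step}(1), however the iteration continues.

Suppose that $v\ne\emptyset$, and let $\alpha=\min(v)$ and $v'=v\setminus\{\alpha\}$. We have $\alpha\in N^r_0\subseteq\Rang(j_{0,\xi})$. Hence $\alpha=j_{0,\xi}(\zeta)$ for some $\zeta\in[\xi,\eta)$. In other words, the place $\alpha$ names an actual later stage of the iteration.

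Apply \ref{tree}(2) in $M_\xi$, obtaining $s$ and a stationary set $\cS$. Continue the iteration generically up to $\zeta$. By \ref{step}(1), $j_{\xi,\zeta}(s)\in\Gamma_\zeta$. By elementarity, $j_{\xi,\zeta}(\cS)$ is stationary in $M_\zeta$. So \ref{step}(2) gives $T\in\bbQ_\zeta$ forcing that there is $N^*\in j_{\xi,\zeta+1}(\cS)$ with
\[
r':=j_{\xi,\zeta+1}(s)\conc N^*\in\Gamma_{\zeta+1}.
\]
By the definition of $\cS$ and elementarity, in $M_{\zeta+1}$ the pair $(r',j_{\xi,\zeta+1}(v'))$ leads into $j_{\xi,\zeta+1}(D)$. Now $\zeta+1<\eta$ and $|v'|<|v|$. By the induction hypothesis for $\boxplus_2$, the iteration can be continued generically from $\zeta+1$ so that $\Gamma_\eta$ meets $j_{\xi,\eta}(D)$. Hence some condition in $\bbR_\eta/(\bar G\rest\xi)$ forces this, and $\boxplus_2$ is proved.

Suppose now that the claim fails for $\eta$. By \ref{itfacts}(3), some $w\in\bbR_\eta$ forces that a particular set $j_{0,\eta}(F)(\kappa_{\xi_1},\dots,\kappa_{\xi_n})$ is dense and open in $\bbP^\eta$ and disjoint from $\Gamma_\eta$. Choose $\xi\in[1,\eta)$ above $\xi_1,\dots,\xi_n$ and above the support of $w$. Let $\bar G\rest\xi$ be generic and contain $w$. Put $D=j_{0,\xi}(F)(\kappa_{\xi_1},\dots,\kappa_{\xi_n})$, so that the given set is $j_{\xi,\eta}(D)$.

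By elementarity, $D$ is dense and open in $j_{0,\xi}(\bbP_\eta)$. By \ref{tree}(1) in $M_\xi$ and the induction hypothesis for $\xi$, there are $r\in\Gamma_\xi$ and $v$ such that $(r,v)$ leads into $D$. Now $\boxplus_2$ contradicts the choice of $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forcing}]
Let $\bar G$ be generic for $\bbR_\lambda$, and write $j=j_{0,\lambda}$ and $M=M_\lambda$. Let $\Gamma$ be the upward closure of $\Gamma_\lambda$ in $j(\bbP_\lambda)$. By \ref{directed} and \ref{generic}, $\Gamma$ is an $M$-generic filter. Clearly $M[\Gamma]\subseteq V[\bar G]$.

Let $\dot X$ be the canonical $\bbP_\lambda$-name for the union of the models $N^p_0$ with $p$ in the generic filter. Let $X$ be the interpretation of $j(\dot X)$ by $\Gamma$. By \ref{true}$(ii)$ and \ref{directed},
\[
X=j[(H_0)^V].
\]
Therefore $M[\Gamma]$ satisfies the following.
\begin{enumerate}
\item[$\bullet$] Every stationary subset of $\omega_1$ from $M$ is stationary. Indeed, by \ref{correct} it is stationary even in $V[\bar G]$.
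\item[$\bullet$] $j(x)\in X\prec j(H_0)$.
\item[$\bullet$] $X\cap j(\lambda)=j[\lambda]$ has order type $\lambda$, which is $\omega_1$ by \ref{correct}(2).
\item[$\bullet$] If a member of $X$ is a stationary subset of $j(\lambda)$ in $M$, then the set associated with it in \ref{forcing}$(c)$ is stationary. Indeed, the member is $j(S)$ for some $S$ which is a stationary subset of $\lambda$ in $V$. The associated set is $S$ itself, and $S$ is stationary in $V[\bar G]$ by \ref{correct}(1).
\end{enumerate}
Some condition in $j(\bbP_\lambda)$ forces these four statements over $M$. They mention only parameters in the range of $j$. By elementarity, in $V$ some $p\in\bbP_\lambda$ forces that all stationary subsets of $\omega_1$ are preserved and that $\dot X$ satisfies $(a)$--$(c)$. The forcing $\bbP_\lambda$ below $p$ is as required.
\end{proof}

\subsection{Chang submodels exist, stable families do not}\label{Chang}\
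\medskip

\begin{proof}[Proof of Theorem \ref{main}]
1) Let $\gA$ be a structure with universe $\lambda$. For $\lambda=\aleph_1$ take $\gA$ itself. For $\lambda=\aleph_2$, expand $\gA$ by a binary function coding injections $\gamma\to\omega_1$ for all $\gamma<\omega_2$. By \ref{mmfacts}(1), the expansion has an uncountable elementary substructure $B$ with $B\cap\omega_1$ countable. For $\gamma\in B$, the set $B\cap\gamma$ injects into $B\cap\omega_1$. So $\otp(B)=\omega_1$.

Let $\lambda\ge\aleph_3$. The hypotheses of \ref{forcing} hold by \ref{mmfacts}(1). Let $x=\langle h_n:n<\omega\rangle$ list Skolem functions for $\gA$, so $x\in V_{\lambda+\omega}$. Let $\bbP$ and $\dot X$ be given by \ref{forcing}. Let $\dot\pi$ name the increasing enumeration of $\dot X\cap\lambda$. It is forced that $\dot\pi$ has domain $\omega_1$ and that its range is closed under each $h_n$. So the following $\aleph_1$ sets are dense in $\bbP$:
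\begin{enumerate}
\item[$\bullet$] for $i<\omega_1$, the set of conditions deciding $\dot\pi(i)$;
\item[$\bullet$] for $n<\omega$ and $i_1,\dots,i_m<\omega_1$, where $m$ is the arity of $h_n$, the set of conditions which for some $i<\omega_1$ force $h_n(\dot\pi(i_1),\dots,\dot\pi(i_m))=\dot\pi(i)$.
\end{enumerate}
By $\MM$, some filter $g$ meets all of them. Let $\pi(i)$ be the value given to $\dot\pi(i)$ by a member of $g$. Since $g$ is a filter, $\pi:\omega_1\to\lambda$ is well defined and increasing, and $B=\Rang(\pi)$ is closed under each $h_n$. So $B$ is the universe of an elementary substructure of $\gA$, and $\otp(B)=\omega_1$.
\smallskip

\noindent
2) Apply part (1) with $\lambda=\mu^+$, after adding constants for $\mu$ and for the finite ordinals. Then $B\cap\mu$ is an infinite proper initial segment of $B$, so it has size $\aleph_0$.
\smallskip

\noindent
3) In the proof of part (1), let $x$ also code $\langle S_\alpha:\alpha<\lambda\rangle$. For $i<\omega_1$ let $\dot T_i$ name $\{i'<\omega_1:\dot\pi(i')\in S_{\dot\pi(i)}\}$. This set is forced to be stationary, by \ref{forcing}$(c)$. By $\MM^{++}$ we may choose $g$ so that each set $\{i':(\exists p\in g)(p\Vdash i'\in\dot T_i)\}$ is stationary. This set is included in $\{i':\pi(i')\in S_{\pi(i)}\}$, which is the set in the statement for $\alpha=\pi(i)$.
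\end{proof}

The deductions below from Chang's conjecture are standard; for part (4) compare \cite[\S3]{KMS}.

\begin{proof}[Proof of Conclusion \ref{concl}]
1) Let $E$ be a club of $\lambda$. Take a structure on $\lambda$ with a constant for $\mu$, the function $\alpha\mapsto\min(E\setminus(\alpha+1))$, and functions $e_n$ such that $a_\alpha\subseteq\{e_n(\alpha):n<\omega\}$. Let $B$ be given by \ref{main}(1). Then $\delta=\sup(B)$ belongs to $E$ and has cofinality $\aleph_1$. For $\alpha\in B$, the set $a_\alpha$ is included in the countable set $B\cap\mu$.
\smallskip

\noindent
2) By part (1) with $\lambda=\mu^+$, there are a countable set $a$ and a family $\cF'\subseteq\cF\cap{}^\omega a$ of size $\aleph_1$. So $\cF$ is not $(\aleph_1,J)$-stable. Suppose that $\cF'$ has pieces and sets $s_f$ as in \ref{free}(2). There are uncountably many pieces. Choose one $f$ from each, and $n_f\in\omega\setminus s_f$. Two of the chosen functions have the same pair $(n_f,f(n_f))$, a contradiction.
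\smallskip

\noindent
3) Combine \ref{main}(2) with \ref{mmfacts}(2).
\smallskip

\noindent
4) For countable $a\subseteq\aleph_\omega$, let $W_a$ be the set of points of the space which vanish on $a$. These sets form a neighbourhood base at the zero function. Given any base $\mathscr B$ of the space, choose for each $U\in\mathscr B$ containing the zero function a countable $a_U$ with $W_{a_U}\subseteq U$. If $U\subseteq W_a$, then $a\subseteq a_U$. So the sets $a_U$ are cofinal among the countable subsets of $\aleph_\omega$, and hence there are more than $\aleph_\omega$ of them. By part (1), uncountably many are included in one countable set $a$. A nonempty member of $\mathscr B$ inside $W_a$ is then included in uncountably many members of $\mathscr B$.
\end{proof}

\end{document}
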